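\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\eps{\varepsilon}
\def\dif{\mathrm{d}}
\def\mE{\mathbb E}
\def\mP{\mathbb P}
\def\mR{\mathbb R}
\def\mZ{\mathbb Z}
\def\one{\mathbf 1}
\def\cG{\mathcal G}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\allowdisplaybreaks

\begin{document}

\title[Burgers equations driven by heavy-tailed noises]{Scaling exponents of stochastic Burgers equations driven by heavy-tailed noises}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the fluctuation and wandering exponents of the inviscid Burgers equation on the line, kicked by Poisson points whose weights have tail index $\alpha>1/2$. They are $\chi=\max\{\frac13,\frac3{2\alpha-1}\}$ and $\xi=\frac{1+\chi}2$. This proves, for this model, the prediction of Zhang and Krug, including the transition to the Kardar--Parisi--Zhang exponents at $\alpha=5$. The proof uses no exact solvability. It combines a covariance formula, localized at the points where two characteristics separate, with an induction on scales.
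\end{abstract}

\maketitle

\section{Introduction}

The randomly forced Burgers equation is a basic model of turbulence and of growing interfaces, and it is natural to ask how its long time behaviour changes when the force has heavy tails. On the circle the qualitative picture does not change. With Gaussian forcing there is a unique and exponentially attracting statistical equilibrium, even without viscosity (cf.\ \cite{EKMS,Bo}). Dong, Xu and Zhang \cite{DXZ} proved that the viscous equation is still exponentially ergodic under $\alpha$-stable forcing.

On the line, relaxation is algebraic and the tail is expected to matter. At time $t$ the velocity potential should fluctuate on a scale $t^\chi$, and the characteristics should wander on a scale $t^\xi$. For light tails, Kardar, Parisi and Zhang \cite{KPZ} predicted $\chi=1/3$ and $\xi=2/3$. For a force made of independent local kicks of tail index $\alpha$, Y.-C.~Zhang \cite{Zh} and Krug \cite{Kr} predicted exponents that vary with $\alpha$. In the form given by Biroli, Bouchaud and Potters \cite{BBP}, the conjecture is
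\begin{align}
\chi=\max\Big\{\frac13,\frac{3}{2\alpha-1}\Big\},\qquad
\xi=\frac{1+\chi}{2}=\max\Big\{\frac23,\frac{\alpha+1}{2\alpha-1}\Big\}.\label{exp}
\end{align}

The regime $\alpha<2$, where a few large weights decide everything, is well understood for last passage percolation and polymers (cf.\ \cite{HM,AL,BT}). See \cite{GGN} for the critical index $\alpha=2$, and \cite{DZ} for the case where the strength of the disorder tends to zero. When $\alpha>2$, the small weights contribute an amount of order $t\gg t^\chi$, and their fluctuations have to be controlled. To approach $\alpha=5$ one needs an upper bound with exponent $1/3$ in a model which is not exactly solvable. The classical proofs of this exponent rely on exact formulas or explicit invariant measures (cf.\ \cite{Jo,CG,BQS}). For other models there are scaling relations (cf.\ \cite{Ch,BSS}) and constructions of global solutions (cf.\ \cite{BCK,Ba,Li} and the survey \cite{BK}). We know of no earlier proof of \eqref{exp} in a model with power law weights of index $\alpha>2$.

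The equation studied here is
\begin{align}
\partial_tu+u\,\partial_xu=-\sum_{n\in\mZ}\delta(t-n)\,\partial_x\omega_n(x),\qquad x\in\mR.\label{SBE}
\end{align}
The potential $\omega_n$ vanishes outside a Poisson set, on which it takes independent heavy-tailed values. This is the point forcing of Bakhtin, Cator and Khanin \cite{BCK}, with random weights and applied at integer times as in \cite{Ba}. As in those papers, the equation is understood variationally: $u=-\partial_xh$, where
$$
h(n+1,y)=\sup_x\big\{h(n,x)+\omega_n(x)-\tfrac12(y-x)^2\big\}.
$$
Our main result, Theorem \ref{Main}, proves \eqref{exp} for the fundamental solution and for every $\alpha>1/2$, which is the whole range in which that solution is finite. The exponents are identified through moments, with errors $t^{o(1)}$. We do not obtain limit laws. The proof uses continuous translations, so it does not cover lattice models.

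Here is the idea of the proof. We write the variance as the integral over $r$ of the derivative of the covariance between the solution and its translate by $r$. After an integration by parts in the position of a Poisson point, only the first and the last common point of two geodesics contribute to this derivative (Lemma \ref{cov}). For bounded weights the derivative is therefore bounded. This gives $2\chi\le\xi$, and together with $2\xi-1\le\chi$ it gives $\chi\le1/3$. For heavy tails one must estimate the product of the weight at a separation point and the angle of separation. We show that at a weight $w$ the microscopic angle can be replaced, on average, by the much smaller angle seen over the time in which fluctuations of size $w$ develop (Theorem \ref{key}). In this way any upper bound on $\chi$ which exceeds \eqref{exp} improves itself.

Several ingredients have antecedents. The combination of integration by parts with a cancellation after two paths meet was suggested to us by the proof of Gu and Quastel \cite{GQ} that white noise is invariant for the stochastic Burgers equation. Closing a variance bound against a tail bound for the transversal displacement follows \cite{CG,BQS}. Shear invariance is used as in \cite{BCK}.

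Section 2 defines the model and derives the consequences of a given fluctuation bound. Section 3 contains the covariance formula and the estimate at separation points. The main theorem is stated and proved in Section 4. The appendix collects elementary deterministic facts.

Throughout, $c$ and $C$ are positive constants which may vary from line to line. They never depend on the time $t$, the truncation level $M$ or the weight scale $w$. We write $\|\cdot\|_k$ for the norm of $L^k(\mP)$. A quantity is \emph{negligible} if it is $O(M^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\section{Preliminaries}

Fix $\alpha>1/2$. Let $\lambda$ be a probability measure on $[1,\infty)$ with a bounded density, such that
\begin{align}
c\,w^{-\alpha}\le\lambda([w,\infty))\le Cw^{-\alpha},\qquad w\ge1.\label{tail}
\end{align}
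Let $\omega$ be a Poisson process on $\mZ\times\mR\times[1,\infty)$ with intensity $(\text{counting})\otimes\dif z\otimes\lambda$. Its points $(s,z,w)$ are called \emph{atoms}, with time $s$, position $z$ and weight $w$. We put $\omega_s(z)=w$ at an atom and $\omega_s(z)=0$ elsewhere.

A path from $p=(s,z)$ to $p'=(s',z')$, where $s<s'$, is a real sequence $\gamma_s=z,\dots,\gamma_{s'}=z'$. Its \emph{value} is
$$
\sum_{s<n<s'}\omega_n(\gamma_n)-\frac12\sum_{s\le n<s'}(\gamma_{n+1}-\gamma_n)^2 .
$$
Let $H(p,p')$ be the maximal value. This is the fundamental solution for the potential of \eqref{SBE}. Since $2\alpha>1$, almost surely $\omega_n(z)=o(z^2)$ as $|z|\to\infty$, so the maximum is finite and attained. Maximizers are called \emph{geodesics}; they are the characteristics of \eqref{SBE}. The \emph{deficit} of a path is the maximal value minus its value. Its \emph{chord} on a time interval is the affine function that agrees with it at both ends. We write
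$$
H_t:=H((0,0),(t,0)),\qquad \kappa_n(\gamma):=\gamma_{n+1}-2\gamma_n+\gamma_{n-1}.
$$
A superscript $M$, as in $\omega^M$, $H^M$, $H_t^M$, means that all atoms of weight greater than $M$ have been deleted.

A geodesic is determined by the set of atoms it visits, and $\lambda$ has a density. Hence the geodesic between two given points is almost surely unique. We use this without comment, also under integrals over the endpoints. The maps $(s,z)\mapsto(s,z+a+bs)$ preserve the law of $\omega$, so that
\begin{align}
H^M(p,p')+\frac{(z'-z)^2}{2(s'-s)}\ \text{ has the same law as }\ H^M_{s'-s}.\label{shear}
\end{align}
We also use the Mecke formula (cf.\ \cite[Theorems 4.1 and 4.4]{LP}): if $\dif q$ is the intensity measure and $f$ is nonnegative or integrable, then
$$
\mE\sum_{q\in\omega}f(q,\omega)=\int\mE f(q,\omega\cup\{q\})\,\dif q,
$$
and likewise for sums over tuples of distinct atoms. Finally, if $(s,z)$ lies at distance $y$ from the line through $(s_1,z_1)$ and $(s_2,z_2)$, with $s_1<s<s_2$, then
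\begin{align}
\frac{(z-z_1)^2}{2(s-s_1)}+\frac{(z_2-z)^2}{2(s_2-s)}-\frac{(z_2-z_1)^2}{2(s_2-s_1)}
=\frac{y^2}{2}\Big(\frac1{s-s_1}+\frac1{s_2-s}\Big).\label{kin}
\end{align}
Distances are always measured at a fixed time.

\begin{definition}
A number $\beta\in(0,3)$ is \emph{admissible} if for all $k\ge1$ and $\eps>0$ there is a $C$ such that
$$
\|H^M_t-\mE H^M_t\|_k\le CM^{1+\eps}\qquad\text{for all }M\ge2,\ 1\le t\le M^\beta.
$$
\end{definition}

We shall prove that every $\beta<\beta_*$ is admissible, where
$$
\beta_*:=\frac1\chi=\min\Big\{3,\frac{2\alpha-1}3\Big\}.
$$
For the rest of this section, $\beta$ is admissible, $\eps>0$ is small and fixed, and $M$ is large. All times lie in $[0,M^3]$.

\begin{lemma}\label{unif}
For $2\le W\le M$ there is a number $\mu_W$ such that w.o.p., uniformly in $W$,
\begin{align}
\Big|H^W(p,p')+\frac{(z'-z)^2}{2(s'-s)}-\mu_W(s'-s)\Big|\le M^\eps W\label{reg}
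\end{align}
simultaneously for all $p,p'$ with $0<s'-s\le W^\beta$ and $|z|,|z'|\le M^6$.
\end{lemma}

\begin{proof}
Put $a(n)=\mE H^W_n$, $N=\lfloor W^\beta\rfloor$ and $b=2M^{\eps/2}W$. For fixed $p,p'$, by \eqref{shear} and Markov's inequality, $H^W(p,p')+(z'-z)^2/(2(s'-s))$ is w.o.p.\ within $b/2$ of $a(s'-s)$. By Lemma \ref{det}, this quantity is Lipschitz in $(z,z')$ with constant at most $M^C$. A union bound over a grid shows that w.o.p.\ it is within $b$ of $a(s'-s)$ for all $p,p'$.

On this event, cut the geodesic of $H^W_{m+n}$ at time $m$. This gives the second of the inequalities
$$
a(m)+a(n)\le a(m+n)\le a(m)+a(n)+4b,\qquad m+n\le N.
$$
The first follows by concatenation. Let $\mu_W=a(N)/N$ and $f(n)=a(n)-\mu_Wn$, and let $|f|$ attain its maximum $f^*$ at $n$. If $n\le N/2$, then $f^*\ge|f(2n)|\ge2f^*-4b$. If $N/2<n<N$, then $|f(N-n)|\ge f^*-4b$, and so $f^*\ge|f(2N-2n)|\ge2f^*-12b$. Since also $f(N)=0$, we get $f^*\le12b$ in all cases.
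\end{proof}

\begin{lemma}\label{straight}
Suppose that \eqref{reg} holds at level $W$. Let $\gamma$ be a path from $P$ to $P'$ with $|\gamma|\le M^6$ and with deficit at most $d$ in $\omega^M$. Suppose that $s_2-s_1\le W^\beta$ and that $\gamma$ visits no weight greater than $W$ at times in $(s_1,s_2)$. Let $L$ be its chord on $[s_1,s_2]$. Then for $s_1<s<s_2$ and $|z|\le M^6$,
\begin{gather}
|\gamma_s-L_s|^2\le(s_2-s_1)(d+4M^\eps W),\label{st1}\\
H^M(P,P')-H^M(P,(s,z))-H^M((s,z),P')\le d+3M^\eps W+\frac{(z-L_s)^2}{(s-s_1)\wedge(s_2-s)}.\label{st2}
\end{gather}
\end{lemma}

\begin{proof}
Let $p_1,p,p_2$ be the points of $\gamma$ at times $s_1,s,s_2$. The value of $\gamma$ on $[s_1,s_2]$ is at least $H^W(p_1,p_2)-d$ and at most $H^W(p_1,p)+W+H^W(p,p_2)$. Now \eqref{reg} and \eqref{kin} give \eqref{st1}. That value is also at most $H^W(p_1,p_2)$. Replacing this part of $\gamma$ by geodesics of $\omega^W$ from $p_1$ to $(s,z)$ and from $(s,z)$ to $p_2$, we get \eqref{st2}.
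\end{proof}

\begin{lemma}\label{trunc}
Let $t\le M^\beta$. Then w.o.p.\ the geodesic of $H_t^M$ satisfies $\max_s\gamma_s^2\le4tM^{1+\eps}$. Moreover,
$$
\mP(\text{the geodesic of $H_t$ visits a weight greater than }M)\le Ct^{3/2}M^{1/2-\alpha+\eps}.
$$
\end{lemma}

\begin{proof}
The first claim is \eqref{st1}. Suppose that the largest weight on the geodesic of $H_t$ lies in $(W/2,W]$, where $W=2^jM$ and $j\ge1$. Then this path is also the geodesic of $H_t^W$. So either the first claim fails with $W$ in place of $M$, or $(0,t)\times\{z^2\le4tW^{1+\eps}\}$ contains an atom of weight greater than $W/2$. These events have total probability at most $Ct^{3/2}W^{1/2-\alpha+\eps}$. Sum over $j$.
\end{proof}

\begin{lemma}\label{resample}
Suppose that $\nu:=\alpha-\frac12-\frac32\beta>0$. Fix $\delta>0$ and assume $\eps<\nu\delta$. Let $M^\delta\le w\le M$ and $\tau\le w^\beta$. Let $\omega'$ be obtained from $\omega$ by resampling the atoms of weight at most $w$ at the times in $(s,s+\tau)$. Then w.o.p.
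$$
|H^M(p,p';\omega)-H^M(p,p';\omega')|\le M^{3\eps}w
$$
for all $p,p'$ with positions in $[-M^5,M^5]$.
\end{lemma}

\begin{proof}
We may assume that \eqref{reg} holds at level $w$ for both environments. Call an atom \emph{heavy} if its weight exceeds $w$. Take a geodesic in $\omega^M$ from $p$ to $p'$, and cut its part in $[s,s+\tau]$ at the heavy atoms that it visits. Each piece can be replaced by a path with the same ends whose value in $\omega'$ is smaller by at most $2M^\eps w$. The weights at the cut points are unchanged. By symmetry, it is enough to show that w.o.p.\ no such geodesic visits $k+2$ heavy atoms in $(s,s+\tau)$, where $k=\lceil M^\eps\rceil$.

Let $q_j=(s_j,z_j,w_j)$, $0\le j\le k+1$, be consecutive heavy atoms on a geodesic, and put $d_j=s_j-s_{j-1}$. For $1\le j\le k$, optimality gives
$$
H^w(q_{j-1},q_j)+w_j+H^w(q_j,q_{j+1})\ge H^w(q_{j-1},q_{j+1}).
$$
By \eqref{reg} and \eqref{kin}, the slopes of the two segments at $q_j$ differ by at most $C(M^\eps w_j)^{1/2}(d_j^{-1}+d_{j+1}^{-1})^{1/2}$. Given the times, the weights, $z_{j-1}$ and $z_j$, this confines $z_{j+1}$ to an interval of length $C(M^\eps w_j\tau\,d_{j+1}/d_j)^{1/2}$. The ratios $d_{j+1}/d_j$ telescope. By the Mecke formula, the expected number of sequences of atoms with $|z_0|,|z_1|\le M^6$ obeying these constraints is at most
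$$
M^C\Big(CM^{\eps/2}\tau^{3/2}\int_w^\infty v^{1/2}\lambda(\dif v)\Big)^k\le M^C\big(CM^{\eps/2}w^{-\nu}\big)^k .
$$
This is negligible.
\end{proof}

\section{A covariance formula and the separation of geodesics}

In this section the environment is $\omega^M$, and we drop the superscript. Let $2\le t\le M^3$, and let $a_0\le a_1$ and $b_0\le b_1$ belong to $[-M^4,M^4]$. For $i=0,1$, \emph{problem $i$} is the maximization from $P_i=(0,a_i)$ to $P_i'=(t,b_i)$. For $p=(s,z)$ with $0<s<t$, set
\begin{gather*}
F_i:=H(P_i,P_i'),\qquad U_i(p):=H(P_i,p)+H(p,P_i'),\\
Q_i(p):=F_i-U_i(p)\ge0,\qquad Q:=Q_0\vee Q_1 .
\end{gather*}
Adding an atom of weight $w$ at $p$ increases $F_i$ by $(w-Q_i(p))_+$. We write
$$
\Delta_s(z):=U_1(p)-U_0(p)=\Delta_s^-(z)+\Delta^+_s(z),\qquad \Delta_s^+(z):=H(p,P_1')-H(p,P_0').
$$
By Lemma \ref{det}, the functions $\Delta_s^\pm$ are locally Lipschitz and nondecreasing. If $\gamma^{i,p}$ is the best path through $p$ in problem $i$ and $g^p:=\gamma^{1,p}-\gamma^{0,p}$, then for almost every $z$,
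\begin{align}
g^p\ge0,\qquad(\Delta^\pm_s)'(z)=g^p_{s\pm1},\qquad \partial_zU_i(p)=\kappa_s(\gamma^{i,p}).\label{der}
\end{align}
Every path of deficit at most $M^2$ in either problem stays in $[-M^5,M^5]$. Thus all the integrands and domains of integration below are bounded by a fixed power of $M$, and events of negligible probability make negligible contributions.

\begin{lemma}\label{cov}
Let $\gamma^1$ be the geodesic of problem $1$, let $0<s<t$, and let $\psi$ be continuous. Then
\begin{align}
\mE\big[\kappa_s(\gamma^1)\psi(F_0)\big]
=\mE\int_1^M\!\!\int_\mR\big[\psi(F_0+y)-\psi(F_0+y-m)\big]\,\dif\Delta_s(z)\,\lambda(\dif w),\label{id}
\end{align}
where $y=(w-Q_0(s,z))_+$ and $m=(w-Q(s,z))_+$. Moreover,
\begin{align}
\mE\big[\kappa_s(\gamma^1)\,\big|\,\omega_n,\ n\ne s\big]=0,\label{mart}
\end{align}
and \eqref{mart} remains true if the truncation level depends on time.
\end{lemma}

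\begin{proof}
Put $x=(w-Q_1(s,z))_+$. Both $x$ and $y$ are compactly supported Lipschitz functions of $z$, and $m=x\wedge y$. The quantity $\kappa_s(\gamma^1)$ vanishes unless $\gamma^1$ visits an atom at time $s$. Up to a null set, an added atom $(s,z,w)$ is visited exactly when $x>0$, and then $\kappa_s=\partial_zx$ by \eqref{der}. So the Mecke formula gives
$$
\mE\big[\kappa_s(\gamma^1)\psi(F_0)\big]=\mE\int_1^M\!\!\int_\mR\psi(F_0+y)\,\partial_zx\,\dif z\,\lambda(\dif w).
$$
This step uses only the atoms at time $s$. With $\psi=1$ it proves \eqref{mart}. Since $y-m=(y-x)_+$, we have
\begin{align*}
\psi(F_0+y)\,\partial_zx&=\psi(F_0+y)\,\partial_zy+\psi(F_0+(y-x)_+)\,\partial_z(x-y)\\
&\quad+\big[\psi(F_0+y)-\psi(F_0+y-m)\big]\partial_z(x-y).
\end{align*}
The first two terms are derivatives in $z$ of compactly supported functions, so they integrate to zero. The third vanishes unless $m>0$. On that open set, $x-y=Q_0-Q_1=\Delta_s+F_0-F_1$.
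\end{proof}

Define
$$
\Lambda(q):=\int_1^M(w-q)_+\lambda(\dif w),\qquad A:=\sum_{0<s<t}\int_\mR\Lambda(Q(s,z))\,\dif\Delta_s(z).
$$
Taking $\psi(f)=f$ in \eqref{id} and using \eqref{mart}, we get
\begin{align}
\mE A=\sum_{0<s<t}\Cov\big(\kappa_s(\gamma^1),F_0\big).\label{idlin}
\end{align}
On $\{Q\le w\}$ the function $\Delta_s$ is within $w$ of $F_1-F_0$. Therefore
\begin{align}
\int\one_{\{Q(s,z)\le w\}}\dif\Delta_s(z)\le2w.\label{triv}
\end{align}
Since $\Lambda(q)\le\int_0^M\one_{\{q\le w\}}\lambda([w,\infty))\dif w$, it follows that
\begin{align}
A\le CtM^{(2-\alpha)_+}\log M.\label{trivA}
\end{align}

The aim of this section is to improve on \eqref{trivA}. To handle high moments we insert a slowly varying factor. Call a function $\Phi$ of the environment \emph{$K$-moderate} if $M^{-K}\le\Phi\le M^K$, and if $\Phi(\omega)\le K\Phi(\omega')$ whenever each of the four numbers $H(P_i,P_j')$ differs by at most $M$ between $\omega$ and $\omega'$. In particular, adding or deleting one atom changes $\Phi$ by a factor of at most $K$.

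\begin{theorem}\label{key}
Let $\alpha>2$ and let $\beta<\beta_*$ be admissible. For all $\rho\in(0,1)$, $\eta>0$ and $K\ge1$ there is a $C$, independent of $t$, $M$ and the endpoints, such that for every $K$-moderate $\Phi$,
\begin{align}
\mE[\Phi A]\le CM^\eta\Big(M^{\rho(3-\beta)/2}+tM^{-\rho(\alpha-2)}\Big)\mE\Phi.\label{keyest}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $M$ is large. Set
$$
I(w):=\frac1{\mE\Phi}\,\mE\Big[\Phi\sum_s\int\one_{\{Q(s,z)\le w\}}\dif\Delta_s(z)\Big],\qquad J(w):=w^{1-\alpha}I(w).
$$
Fix a small $\delta\in(0,\rho)$ and let $J^*:=\sup_{w\ge M^\delta}J(w)$. By \eqref{triv}, $J(w)\le2tw^{2-\alpha}$, so $J^*$ is finite. Note that $\nu=\alpha-\frac12-\frac32\beta>0$. We claim that for all small $\eps>0$,
\begin{align}
J(w)\le M^{C_0\eps}\big(w^{(3-\beta)/2}+w^{-\nu}J^*\big),\qquad M^\delta\le w\le M^\rho,\label{rec}
\end{align}
where $C_0$ depends only on $\alpha$. We prove this in Steps 1--3 and conclude in Step 4.

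\medskip
(Step 1). We first split $I(w)$ into three parts. By time reversal, it suffices to bound the part coming from $\dif\Delta_s^+=g^p_{s+1}\dif z$. Put
$$
\tau:=\lfloor w^\beta/\log^2M\rfloor,\qquad \bar w:=M^{3\eps}w .
$$
We take $\eps$ so small that $\eps<\nu\delta$ and $\rho+3\eps<1$.

By \eqref{triv}, the times $s$ within $w^\beta$ of $0$ or $t$ contribute at most $Cw^{2-\alpha+\beta}=Cw^{(3-\beta)/2-\nu}$ to $J(w)$. From now on $w^\beta<s<t-w^\beta$, and $p=(s,z)$ carries no atom.

As before, an atom is heavy if its weight exceeds $w$. For a heavy atom $q$ with time $s_q\ne s$ and position $z_q$, let $Q_i(p,q)$ be the least deficit of a path through $p$ and $q$ in problem $i$. Let $Q^*(p)$ be the infimum of $Q_i(p,q)$ over $i=0,1$ and all heavy $q$ with $0<|s_q-s|<\tau$. A point $p$ with $Q(p)\le w$ is \emph{good} if $Q^*(p)>20\bar w$, and \emph{bad} otherwise.

\medskip
(Step 2). In this step we treat the good points. Fix $p$ with $|z|\le M^5$. For $j=0,1,2$, let
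$$
\cG_j:=\big\{Q(p)\le w+4j\bar w,\ \ Q^*(p)>(20-4j)\bar w\big\}.
$$
Thus $\cG_0$ is the event that $p$ is good, and $\cG_0\subset\cG_2$. On $\cG_2$ we have $Q(p)\le9\bar w<Q^*(p)$, so neither $\gamma^{0,p}$ nor $\gamma^{1,p}$ visits a heavy atom in $(s-\tau,s+\tau)$.

Let $\omega'$ be as in Lemma \ref{resample}. It has the same heavy atoms as $\omega$. Apart from the weight of $q$, each of $Q_i(p)$ and $Q_i(p,q)$ is a signed sum of at most four values of $H$. Hence w.o.p.\ $\Phi(\omega)$ and $\Phi(\omega')$ are comparable, and
\begin{align}
\one_{\cG_0}(\omega)\le\one_{\cG_1}(\omega')\le\one_{\cG_2}(\omega).\label{sand}
\end{align}
Let $\hat\gamma^i$ be the geodesic from $p$ to $P_i'$ in the environment obtained from $\omega$ by deleting the heavy atoms at times in $(s,s+\tau)$. Put $\hat g=\hat\gamma^1-\hat\gamma^0\ge0$. On $\cG_2$ we have $\hat g=g^p$ on $[s,t]$.

The remaining atoms of $\omega$ in $(s,s+\tau)$ are independent of $\omega'$. By \eqref{mart}, the function $n\mapsto\mE[\hat g_n|\omega']$ is affine on $[s,s+\tau]$, and it vanishes at $s$. Therefore
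$$
\mE[\hat g_{s+1}|\omega']=\tau^{-1}\mE[\hat g_{s+\tau}|\omega'].
$$
Using \eqref{sand} twice, we obtain, up to negligible terms,
\begin{align}
\mE\big[\Phi\one_{\cG_0}g^p_{s+1}\big]
&\le K\,\mE\big[(\Phi\one_{\cG_1})(\omega')\,\hat g_{s+1}\big]\notag\\
&=\frac K\tau\,\mE\big[(\Phi\one_{\cG_1})(\omega')\,\hat g_{s+\tau}\big]
\le\frac{K^2}\tau\,\mE\big[\Phi\one_{\cG_2}g^p_{s+\tau}\big].\label{macro}
\end{align}
On $\cG_2$, apply \eqref{st1} to both paths $\gamma^{i,p}$ on $[s-\tau,s+\tau]$, with $W=w$ and $d=9\bar w$. It shows that w.o.p.\ both chords pass within $M^{2\eps}\sqrt{w\tau}$ of $p$. Hence
\begin{align}
g^p_{s+\tau}\le g^p_{s+\tau}+g^p_{s-\tau}\le4M^{2\eps}\sqrt{w\tau}.\label{angle}
\end{align}

Now suppose that $\cG_2$ holds and $g^p_{s+\tau}>0$. Add an atom at $p$ with weight in $(9\bar w,M]$. The geodesics of the two problems become $\gamma^{0,p}$ and $\gamma^{1,p}$. So the new atom has the following properties: it is heavy; it lies on both geodesics; they visit no other heavy atom in $(s-\tau,s+\tau)$; and they are apart at time $s+\tau$.

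At most one atom of an environment can have these properties. Indeed, the times at which the geodesics agree form an interval. Two such atoms, at times $s<s'$, would therefore satisfy $s'<s+\tau$, which is excluded. By the Mecke formula,
$$
\lambda((9\bar w,M])\sum_s\int\mE\big[\Phi\one_{\cG_2}\one_{\{g^p_{s+\tau}>0\}}\big]\dif z\le K\,\mE\Phi .
$$
By \eqref{tail}, $\lambda((9\bar w,M])\ge c\bar w^{-\alpha}$. Combining this with \eqref{macro} and \eqref{angle}, we see that the good points contribute at most
$$
Cw^{1-\alpha}\,\bar w^{\alpha}M^{2\eps}\sqrt{w/\tau}\le M^{(3\alpha+3)\eps}w^{(3-\beta)/2}
$$
to $J(w)$.

\medskip
(Step 3). In this step we treat the bad points. Say that a heavy atom has \emph{class} $j\ge1$ if its weight lies in $(2^{j-1}w,2^jw]$. There are at most $C\log M$ classes. Put
$$
W_j:=(2^jw)\wedge M,\qquad \ell_j:=M^{2\eps}\sqrt{W_j\tau}.
$$
We may assume that \eqref{reg} holds at all the levels $W_j$.

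Call a heavy atom $q$ \emph{relevant} to $p$ if $\min_iQ_i(p,q)\le20\bar w$. For a bad point $p$, let $j$ be the largest index for which there is a relevant atom of class $j$ with $0<|s_q-s|<j\tau$. Such an index exists by the definition of a bad point. \emph{Assign} $p$ to one such atom $q$. Then no relevant atom of weight greater than $W_j$ has its time in the interior of
$$
T:=[s-(j+1)\tau,\ s+(j+1)\tau].
$$
The length of $T$ is at most $w^\beta$.

Choose $i$ with $Q_i(p,q)\le20\bar w$, and a best path $\pi$ through $p$ and $q$ in problem $i$. On the side of $s$ which does not contain $s_q$, it agrees with $\gamma^{i,p}$. The three paths $\gamma^{0,p}$, $\gamma^{1,p}$, $\pi$ pass through $p$ and have deficit at most $20\bar w$, so every heavy atom on them is relevant. Thus Lemma \ref{straight} applies on $T$ with $W=W_j$, and each path is within $\ell_j$ of its chord.

The chords of $\gamma^{0,p}$ and $\gamma^{1,p}$ are ordered, and they are within $2\ell_j$ of each other at the midpoint $s$. So they are within $4\ell_j$ of each other on $T$. The same is true of the chords of $\pi$ and $\gamma^{i,p}$, which agree at one end of $T$. Consequently,
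\begin{align}
\text{on $T$, the three paths and their chords are within $C\ell_j$ of one another.}\label{close}
\end{align}
We distinguish two cases.

\emph{Case $s_q<s$.} Deleting $q$ changes neither $\Delta_s^+$ nor the part of $\gamma^{0,p}$ after time $s$. After the deletion, $Q(p)\le w+W_j\le2W_j$. By \eqref{close}, $q$ is within $C\ell_j$ of the line through $p$ and the point of $\gamma^{0,p}$ at the right end of $T$. This line does not depend on $q$. Hence, for given $p$ and $j$, the possible atoms $q$ form a set of intensity at most $Cj\tau\ell_jW_j^{-\alpha}$. By the Mecke formula, this case contributes to $I(w)$ at most
\begin{align}
C\sum_jj\tau\ell_jW_j^{-\alpha}I(2W_j).\label{bad1}
\end{align}

\emph{Case $s_q>s$.} Fix $q$ and $s$, and let $Z$ be the set of $z$ for which $(s,z)$ is assigned to $q$. Let $z\in Z$. Follow $\gamma^{0,p}$ until time $s_q$ and then go optimally to $P_1'$; do the same with the indices exchanged. This gives
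$$
\Delta^+_{s_q}(\gamma^{0,p}_{s_q})\le\Delta^+_s(z)\le\Delta^+_{s_q}(\gamma^{1,p}_{s_q}).
$$
So $\Delta^+_s(z)=\Delta^+_{s_q}(y)$ for some $y\in[\gamma^{0,p}_{s_q},\gamma^{1,p}_{s_q}]$. The time $s_q$ is at distance at least $\tau$ from both ends of $T$. By \eqref{close} and \eqref{st2}, $y$ belongs to
$$
Y:=\big\{y:\ |y-z_q|\le C\ell_j,\ \ Q(s_q,y)\le M^{5\eps}W_j\big\}.
$$
For a continuous nondecreasing function $f$, the integral $\int_Z\dif f$ is the Lebesgue measure of $f(Z)$. Therefore
$$
\int_Z\dif\Delta_s^+\le\int_Y\dif\Delta^+_{s_q}.
$$
Deleting $q$ does not change $\Delta^+_{s_q}$ or $U_i(s_q,\cdot)$, and does not increase $F_i$. So it can only enlarge $Y$. Apply the Mecke formula to $q$, integrate over $z_q$, and sum over the at most $j\tau$ values of $s$. This case contributes to $I(w)$ at most
\begin{align}
C\sum_jj\tau\ell_jW_j^{-\alpha}I(M^{5\eps}W_j).\label{bad2}
\end{align}

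Since $I(v)\le v^{\alpha-1}J^*$ for $v\ge M^\delta$, by \eqref{bad1} and \eqref{bad2} the bad points contribute at most
$$
CM^{5\alpha\eps}w^{1-\alpha}\tau^{3/2}\sum_jjW_j^{-1/2}J^*\le CM^{5\alpha\eps}w^{-\nu}J^*
$$
to $J(w)$, up to a negligible term. This proves \eqref{rec}.

\medskip
(Step 4). Choose $\eps$ with $C_0\eps<\min\{\nu\delta,\delta\}$. For large $M$ the coefficient of $J^*$ in \eqref{rec} is at most $1/2$. For $w\ge M^\rho$ we use $J(w)\le2tw^{2-\alpha}$. This gives
$$
J^*\le2M^{\delta+\rho(3-\beta)/2}+4tM^{-\rho(\alpha-2)}.
$$
For $w\le M^\delta$ we have $I(w)\le I(M^\delta)\le M^{\alpha\delta}J^*$. Hence
$$
\frac{\mE[\Phi A]}{\mE\Phi}\le\int_0^M\lambda([w,\infty))I(w)\,\dif w\le C(M^{\alpha\delta}+\log M)J^*.
$$
Taking $\delta$ small, we obtain \eqref{keyest}.
\end{proof}

\section{Scaling exponents of the Burgers equation driven by heavy-tailed kicks}

Let $H_t'$ be an independent copy of $H_t$. Let $\Gamma_t:=\max_s|\gamma_s|$, where $\gamma$ is the geodesic from $(0,0)$ to $(t,0)$. We can now state the main result.

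\begin{theorem}\label{Main}
Let $\alpha>1/2$, let $\lambda$ have a bounded density and satisfy \eqref{tail}, and define $\chi$ and $\xi$ by \eqref{exp}. Let $Y_t$ be either $|H_t-H_t'|$ or $\Gamma_t^2/t$.
\begin{enumerate}[(i)]
\item For every $\eps>0$ there is a $C$ such that
$$
\mP(Y_t>h)\le Ct^{3/2}h^{1/2-\alpha+\eps}\qquad\text{for all }t\ge1,\ h\ge t^{\chi+\eps}.
$$
\item For every $\eps>0$ and all large $t$, we have $\mP(Y_t>t^{\chi-\eps})\ge t^{-\eps}$.
\item For every $\theta\in(0,\alpha-\frac12)$, as $t\to\infty$,
$$
\mE|H_t-H_t'|^\theta=t^{\theta\chi+o(1)},\qquad \mE\,\Gamma_t^{2\theta}=t^{2\theta\xi+o(1)}.
$$
\end{enumerate}
In particular,
$$
\Var H_t=
\begin{cases}
t^{6/(2\alpha-1)+o(1)},&5/2<\alpha\le5,\\
t^{2/3+o(1)},&\alpha\ge5.
\end{cases}
$$
\end{theorem}

\begin{proof}
There are six steps.

\medskip
(Step 1). We prove that every $\beta\in(0,\beta_*)$ is admissible. Since $0\le H_t^M\le tM$, only large $M$ matter. Use the setting of Section 3 with $a_0=b_0=0$ and $a_1=b_1=r$, and write $F_1=F(r)$ and $A=A(r)$. By Lemma \ref{det}, $F'(r)=-\sum_s\kappa_s(\gamma^1)$. By the same lemma, $F(r)$ depends only on the atoms within distance $t\sqrt M$ of $r$. So $F(R)$ is an independent copy of $F_0$ for $R=3t\sqrt M$.

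Let $k\ge4$ be even, $X=F_0-\mE F_0$ and $\sigma=M+\|X\|_k$. By \eqref{id} with $\psi(f)=(f-\mE F_0)^{k-1}$,
\begin{align}
\mE X^k=\mE\big[(F(0)-F(R))X^{k-1}\big]\le k\int_0^R\mE\big[(M+|X|)^{k-2}A(r)\big]\dif r.\label{mom}
\end{align}
Put
$$
\Xi_r:=F_0+F_1-H^M(P_0,P_1')-H^M(P_1,P_0')\ge0 .
$$
If $A(r)>0$, there is a $p$ with $Q(p)\le M$. Exchanging the two best paths at $p$ then shows that $\Xi_r\le2M$. So the integrand in \eqref{mom} is at most $9\,\mE[\Phi_rA(r)]$, where
$$
\Phi_r:=(M+|X|)^{k-2}(1+\Xi_r/M)^{-2}.
$$
This function is $K$-moderate, with $K$ depending only on $k$. By \eqref{shear}, $\mE\Xi_r=r^2/t$, and $V:=|\Xi_r-r^2/t|$ satisfies $\|V\|_k\le4\sigma$. Since $r^2/t\le(M+V)(1+\Xi_r/M)$, H\"older's inequality gives
$$
\mE\Phi_r\le C\sigma^{k-2}\min\{1,\sigma^2t^2r^{-4}\}.
$$
Suppose that $\mE[\Phi_rA(r)]\le D\,\mE\Phi_r$ for all $r\in[0,R]$. Then \eqref{mom} yields $\sigma^k\le CM^k+CD\sigma^{k-2}\sqrt{\sigma t}$, that is,
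\begin{align}
\sigma\le C\big(M+D^{2/3}t^{1/3}\big).\label{close2}
\end{align}

By \eqref{trivA} and \eqref{close2}, the number $\min\{1,(2\alpha-1)/3\}$ is admissible. This settles the case $\alpha\le2$. Let $\alpha>2$, let $\bar\beta$ be the supremum of the admissible numbers, and suppose that $\bar\beta<\beta_*$. Choose $\rho<1$ with $1+\frac23\rho(\alpha-2)>\bar\beta$. Since $\bar\beta<3$, we can then choose an admissible $\beta<\bar\beta$ with $3-\rho(3-\beta)>\bar\beta$. By Theorem \ref{key} and \eqref{close2}, for every $\eta>0$,
$$
\sigma\le CM^\eta\big(M+M^{\rho(3-\beta)/3}t^{1/3}+tM^{-2\rho(\alpha-2)/3}\big).
$$
Hence $\min\{3-\rho(3-\beta),\,1+\frac23\rho(\alpha-2)\}$ is admissible. This number exceeds $\bar\beta$, a contradiction.

\medskip
(Step 2). We prove (i), and reduce (iii) to (ii). Given a large $h\ge t^{\chi+\eps}$, put $M=h^{1-\eta}$. If $\eta$ is small in terms of $\eps$, then $t\le M^\beta$ for a fixed $\beta<\beta_*$. By Step 1 and Lemma \ref{trunc}, the analogue of $Y_t$ for $\omega^M$ is w.o.p.\ at most $h$. It differs from $Y_t$ with probability at most $Ct^{3/2}M^{1/2-\alpha+\eta}$. This proves (i).

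Since $t^{3/2}\le t^{\chi(\alpha-1/2)}$, integrating (i) gives $\mE Y_t^\theta\le t^{\theta\chi+o(1)}$ for $\theta<\alpha-\frac12$. The opposite inequality follows from (ii). So only (ii) remains, and it suffices to prove it with a fixed multiple of $\eps$ in place of $\eps$. From now on, $\eps$ is small and
$$
M:=t^{\chi+\eps}.
$$

\medskip
(Step 3). We prove (ii) for $\alpha\le5$. In this case $t^{3/2}=t^{\chi(\alpha-1/2)}$. Let $\eta$ be small in terms of $\eps$, and put $h=M^{1+2\eta}$. Consider the following independent events:
\begin{itemize}
\item \eqref{reg} holds with $W=M$ and with $\eta$ in place of $\eps$;
\item no atom in $(0,t)\times[-\sqrt{th},\sqrt{th}]$ has weight greater than $M$;
\item some atom in $[t/3,2t/3]\times(\sqrt{th},2\sqrt{th})$ has weight at least $11h$.
\end{itemize}
The probabilities of the first two tend to one. The third has probability at least $ct^{3/2}h^{1/2-\alpha}\ge t^{-C\eps}$.

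Suppose that all three occur. By \eqref{kin}, a detour through the atom in the third event costs at most $9h$ in kinetic energy. So by \eqref{reg}, $H_t\ge\mu_Mt+h$, while $H_t^M\le\mu_Mt+h/2$. The geodesic must then visit a weight greater than $M$, and hence $\Gamma_t^2/t>h$. By Lemmas \ref{unif} and \ref{trunc}, $H_t'\le\mu_Mt+h/2$ with probability tending to one. Thus also $|H_t-H_t'|\ge h/2$ with probability at least $t^{-C\eps}$.

\medskip
(Step 4). In the remaining steps $\alpha>5$, so $M=t^{1/3+\eps}$. Use the setting of Section 3 with $a_0=a_1=b_0=0$ and $b_1=r$. Let $\gamma^0,\gamma^1$ be the two geodesics and put $g=\gamma^1-\gamma^0\ge0$. By \eqref{mart}, $\mE g_1=r/t$. In this step we show that
\begin{align}
\mE A\ge ct^{-\eps},\qquad 1\le r\le t^{2/3}.\label{low}
\end{align}

By \eqref{tail} and the bound $\Lambda(q)\ge\lambda([q+1,M])$, there is a small $c_1>0$ such that
\begin{align}
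\lambda([q,c_1M])\le C\Lambda(2q+2),\qquad q\ge0.\label{over}
\end{align}
Let $E$ be the event that neither geodesic visits a weight greater than $c_1M$, and that neither spends $\lfloor t^\eps\rfloor$ consecutive interior times off the atoms. Then $\mP(E)\to1$, uniformly in $r$. For the first condition, use Lemma \ref{trunc} and shear invariance. If the second fails, then by Lemma \ref{det}(i) there is a line which has no atom at distance less than $1$ at $\lfloor t^\eps\rfloor$ consecutive times. A union bound over a grid of lines shows that this has probability at most $t^C\mathrm e^{-ct^\eps}$.

Let $s_*<t$ be the last time at which $g$ vanishes. Let $n$ be the first later time at which one of the geodesics visits an atom, or $n=t$ if there is none. Then $g_n=(n-s_*)g_{s_*+1}$, and $n-s_*\le t^\eps$ on $E$. If $g_n\ge1$, it follows that $g_{s_*+1}\ge t^{-\eps}$. If $g_n<1$, then $n<t$, and by Lemma \ref{det}(i) both geodesics visit atoms at time $n$. So $E$ is covered by the events
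\begin{align*}
E_1&:=\{g_1\ge t^{-\eps}\},\qquad E_2:=E\cap\{s_*\ge1,\ g_{s_*+1}\ge t^{-\eps}\},\\
E_3&:=E\cap\{\text{at some time $s$ both geodesics visit atoms and }0<g_s<1\}.
\end{align*}
Markov's inequality gives $\mP(E_1)\le t^{\eps-1/3}$.

On $E_2$ the geodesics agree up to time $s_*$ and have different values of $\kappa_{s_*}$. So their common point at time $s_*$ is an atom. By the Mecke formula, \eqref{der} and \eqref{over},
$$
\mP(E_2)\le t^\eps\,\mE\sum_s\int\lambda([Q(s,z),c_1M])\,\dif\Delta_s(z)\le Ct^\eps\,\mE A .
$$

For $E_3$, add two atoms $(s,z_0,w_0)$ and $(s,z_1,w_1)$ with $0<z_1-z_0<1$ and $w_0,w_1\le c_1M$. If $\gamma^i$ visits the $i$-th of them for $i=0,1$, then $w_i\ge Q_i(s,z_i)$ and
$$
U_0(s,z_1)-U_0(s,z_0)\le w_0-w_1\le U_1(s,z_1)-U_1(s,z_0).
$$
This confines $w_0-w_1$ to an interval of length $\Delta_s(z_1)-\Delta_s(z_0)$. Put $q=\max_iQ_i(s,z_i)$. By Lemma \ref{det}(iv), $Q(s,\cdot)\le2q+2$ on $[z_0,z_1]$. As $\lambda$ has a bounded density, the possible pairs $(w_0,w_1)$ have measure at most
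$$
C\lambda([q,c_1M])\big(\Delta_s(z_1)-\Delta_s(z_0)\big)\le C\int_{z_0}^{z_1}\Lambda(Q(s,z))\,\dif\Delta_s(z).
$$
Integrating over $z_0,z_1$ and summing over $s$, we get $\mP(E_3)\le C\,\mE A$. These three bounds prove \eqref{low}.

\medskip
(Step 5). We prove (ii) for $|H_t-H_t'|$. Keep the setting of Step 4, and write $F_1=G(r)$ and $X=F_0-\mE F_0$. By Lemma \ref{det}(ii), $\sum_s\kappa_s(\gamma^1)=-G'(r)-\gamma^1_1$. By reflection symmetry, $\mE[\gamma_1^0X]=0$. So \eqref{idlin} becomes
$$
\mE A=-\mE[G'(r)X]-\mE[g_1X].
$$
Here $g_1\ge0$ has mean $r/t$, and $|X|\le t^{1/3+2\eps}$ w.o.p.\ by Step 1. Also $\Var G(r)=\mE X^2$ by \eqref{shear}. Integrate over $r\in[0,R]$ with $R=t^{2/3-4\eps}$. By \eqref{low},
$$
ct^{2/3-5\eps}\le2\,\mE X^2+R^2t^{-2/3+2\eps}+1 .
$$
The middle term on the right equals $t^{2/3-6\eps}$. Hence $\mE X^2\ge ct^{2/3-5\eps}$. Let $X'$ be an independent copy of $X$. Since $\|X\|_4\le Ct^{1/3+2\eps}$, the Paley--Zygmund inequality gives
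\begin{align}
\mP\big(|X-X'|\ge t^{1/3-3\eps}\big)\ge ct^{-18\eps}.\label{PZ}
\end{align}
By Lemma \ref{trunc}, the truncation at $M$ affects the geodesic or its value with probability at most $Ct^{-(\alpha-5)/4}$. For small $\eps$ this is $o(t^{-18\eps})$, so the bound \eqref{PZ} holds also for $|H_t-H_t'|$.

\medskip
(Step 6). Finally we prove (ii) for $\Gamma_t$. Return to the translates $F(r)$ of Step 1. Apply Theorem \ref{key} with $\Phi=1$, $\rho=3/(\alpha-2)$ and $\beta$ close to $3$. It gives $\mE A(r)\le Ct^\eps$. Put $\ell=t^{2/3-26\eps}$. By \eqref{idlin},
$$
\mE\big(F(3\ell)-F(0)\big)^2=2\int_0^{3\ell}\mE A(r)\,\dif r\le C\ell t^\eps .
$$
Therefore
\begin{align}
\mP\big(|F(3\ell)-F(0)|\ge t^{1/3-3\eps}\big)\le Ct^{-19\eps}.\label{near}
\end{align}
Let $\pi_t$ be the probability that the geodesic of $H_t^M$ leaves $[-\ell,\ell]$. Let $\tilde F(r)$ be defined like $F(r)$, but using only the paths that stay within distance $\ell$ of $r$. Then $\tilde F(0)$ and $\tilde F(3\ell)$ are independent with the same law, and $\mP(\tilde F(r)\ne F(r))\le\pi_t$. So the probabilities in \eqref{PZ} and \eqref{near} differ by at most $4\pi_t$, and $\pi_t\ge ct^{-18\eps}$. Removing the truncation as in Step 5, we obtain
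$$
\mP\big(\Gamma_t>t^{2/3-26\eps}\big)\ge ct^{-18\eps}.
$$
This proves (ii) in the last case, and with it the theorem.
\end{proof}

\section{Appendix: The deterministic variational problem}

The following facts are standard. We prove them in the form used above.

\begin{lemma}\label{det}
Consider a locally finite set of atoms with weights in $[1,M]$. Let $p=(s,z)$, $p'=(s',z')$ and $N=s'-s\ge1$.
\begin{enumerate}[(i)]
\item A path from $p$ to $p'$ of deficit at most $d$ stays within $\sqrt{N(NM+d)}$ of its chord. If a geodesic $\gamma$ visits no atom at an interior time $n$, then $\kappa_n(\gamma)=0$, and no atom at time $n$ is at distance less than $1$ from $\gamma_n$.
\item $H(p,p')$ is locally Lipschitz in $(z,z')$. Almost everywhere, and wherever the geodesic is unique, a geodesic $\gamma$ satisfies
$$
\partial_zH=\gamma_{s+1}-z,\qquad\partial_{z'}H=\gamma_{s'-1}-z'.
$$
\item Let $p_i=(s,z_i)$ and $p_i'=(s',z_i')$, with $z_0\le z_1$ and $z_0'\le z_1'$. Then
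$$
H(p_0,p_0')+H(p_1,p_1')\ge H(p_0,p_1')+H(p_1,p_0').
$$
If the geodesics $\gamma^i$ from $p_i$ to $p_i'$ are unique, then $\gamma^0\le\gamma^1$, and the times at which they agree form an interval.
\item For $s<n<s'$, let $q(y)=H(p,p')-H(p,(n,y))-H((n,y),p')$. Then $\sqrt q$ is $1$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Such a path has kinetic energy at most $NM+d$ above that of its chord. Now use \eqref{kin}. Moving $\gamma_n$ by $x$ changes the kinetic energy by $x^2-\kappa_n(\gamma)x$. If $\gamma_n$ carries no atom, optimality forces $\kappa_n(\gamma)=0$. A move to an atom at distance less than $1$ would then increase the value.

(ii) Among the paths through a given set of atoms, the piecewise affine one has the least kinetic energy. By (i), locally in $(z,z')$ only finitely many sets of atoms matter. So $H$ is locally a maximum of finitely many quadratic polynomials. The stated expressions are the derivatives of a maximizing polynomial.

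(iii) For any two paths $\gamma$ and $\gamma'$, the pair $\gamma\wedge\gamma'$, $\gamma\vee\gamma'$ collects the same total weight and has no greater total kinetic energy. Applied to geodesics from $p_0$ to $p_1'$ and from $p_1$ to $p_0'$, this gives the inequality. Applied to $\gamma^0$ and $\gamma^1$, it shows that $\gamma^0\wedge\gamma^1$ is a geodesic, which must then equal $\gamma^0$. If the two geodesics agree at two times, their parts between those times can be exchanged without loss. By uniqueness these parts coincide.

(iv) Let $\kappa$ be the value of $\kappa_n$ for a best path through $(n,y)$. Moving only its $n$-th point gives
$$
0\le q(y+x)\le q(y)-\kappa x+x^2\qquad\text{for all }x.
$$
Hence $|\kappa|\le2\sqrt{q(y)}$, and $q(y+x)\le(\sqrt{q(y)}+|x|)^2$.
\end{proof}

\end{document}
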